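\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\N}{\mathbf N}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\kk}{\mathbf k}
\newcommand{\Proj}{\mathbf P^1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{A single asymptotic cone detects uniform lattices of higher rank.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
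Let $X$ be an irreducible symmetric space of non-compact type and of rank at least two.
We show that if one asymptotic cone of a finitely generated group is homeomorphic to an asymptotic cone of $X$, then the group acts properly and co-compactly by isometries on $X$.
The group is not assumed to be finitely presented.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{}
An asymptotic cone of a finitely generated group $G$ is a limit, along an ultra-filter, of copies of $G$ whose word metrics have been divided by numbers $d_n$ tending to infinity \cite{Gro81,DriWil}.
It only records the geometry of $G$ near the scales $d_n$.
These scales may be very sparse, and different choices may produce non-homeomorphic cones \cite{ThoVel}.
It is therefore remarkable that one cone sometimes determines the structure of the whole group.
By the work of E.~Hrushovski, a finitely generated group with one locally compact cone is virtually nilpotent \cite{Hru,Sap}.
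In negative curvature there is the following statement.

\begin{theo}[Kapovich-Kleiner {\cite[Theorem 8.1]{OOS}}]
\label{res: KK}
A finitely presented group which has an $\R$-tree among its asymptotic cones is hyperbolic.
\end{theo}

R.~Coulon, M.~Hull and C.~Kent viewed this result as a Cartan-Hadamard theorem and extended it to relatively hyperbolic groups \cite{CHK}.
In their theorem the tree is replaced by a tree-graded space whose pieces are limits of cosets.
Both statements become false without a finiteness assumption on the presentation, because of lacunary hyperbolic groups \cite{OOS}.

\paragraph{}
The higher rank counterparts of $\R$-trees are Euclidean buildings.
B.~Kleiner and B.~Leeb proved that the cones of a symmetric space $X$ of non-compact type are Euclidean buildings.
They also showed that these buildings are topologically rigid when $X$ is irreducible of rank at least two.
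This led them to the next theorem, of which A.~Eskin and B.~Farb gave another proof \cite{EskFar}.

\begin{theo}[Kleiner-Leeb \cite{KL}]
\label{res: QI}
Let $X$ be an irreducible symmetric space of non-compact type and of rank at least two.
A finitely generated group which is quasi-isometric to $X$ acts properly and co-compactly by isometries on $X$.
\end{theo}

The hypothesis provides one map from $G$ to $X$ which is controlled at every scale.
The same is true of the sublinear equivalences of Y.~Cornulier \cite{Cor}, under which the rigidity of lattices was studied by I.~Grayevsky \cite{Gra}.
Comparing Theorems~\ref{res: KK} and~\ref{res: QI}, one may ask whether a single cone is enough in higher rank.
We prove that it is, and that only the topology of this cone matters.

\begin{theo}
\label{res: main}
Let $X$ be an irreducible symmetric space of non-compact type and of rank at least two.
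Let $G$ be a finitely generated group.
If some asymptotic cone of $G$ is homeomorphic to some asymptotic cone of $X$, then $G$ acts properly and co-compactly by isometries on $X$.
\end{theo}

The converse is clear.
Thus, up to a finite normal subgroup, the uniform lattices of $\operatorname{Isom}(X)$ are characterized among all finitely generated groups by the homeomorphism type of one cone.
In contrast with Theorem~\ref{res: KK}, finite presentability is a conclusion here: there are no ``lacunary'' versions of these lattices.

\paragraph{}
Here is the strategy.
The main obstacle is that a homeomorphism between two cones need not be a limit of maps from $G$ to $X$.
The two cones may even involve different ultra-filters.
So we have to recover the real numbers from the group $G$.

The cone of $X$ is the building of an algebraic group over a valued field $K$, called a Robinson field \cite{Tho,KraTen,KSTT}.
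By theorems of Kleiner-Leeb and J.~Tits, its homeomorphisms are built from matrices and automorphisms of $K$.
This remains true in every ultra-power.
A definability argument then shows that $K$, with its operations and its absolute value, is a limit of \emph{finite} structures made of tuples of elements of $G$.

The central step is a stability theorem for these finite structures (Theorem~\ref{res: field}).
It says that they are approximations of $\R$ or $\C$ with exponential precision, at a scale $s_n$ that they determine themselves.
One can think of it as a finitary analogue of the classification of connected locally compact fields.
It yields maps from large balls of $G$ to $\operatorname{Isom}(X)$ which are homomorphisms up to errors smaller than every power of $e^{-s_n}$.

It remains to correct these maps.
The representation variety of $G$ is cut out by finitely many relations, even if $G$ is not finitely presented.
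Hence there is a true representation which is very close to our map on the generators.
The Margulis lemma of E.~Breuillard, B.~Green and T.~Tao \cite{BGT} gives $d_n = O(s_n^2)$, so the errors stay small on the whole ball.
Finally $X$ is simply connected, and a covering argument of Cartan-Hadamard type shows that the action is proper.

\paragraph{Outline of the paper.}
Section~\ref{sec: generalities} contains the background on ultra-products, Robinson fields and cones of symmetric spaces.
It ends with a weak form of the main theorem, in which an approximate representation is given (Theorem~\ref{res: weak}).
This weak form is proved in Section~\ref{sec: correction}.
Section~\ref{sec: fields} deals with finite approximations of Robinson fields.
In Section~\ref{sec: proof} we reduce Theorem~\ref{res: main} to the weak form.
Section~\ref{sec: comments} gives some consequences and open questions.

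\section{Generalities about ultra-limits.}
\label{sec: generalities}

\subsection{Internal sets and asymptotic cones}

Let $\omega$ be a non-principal ultra-filter on $\N$.
An \emph{internal set} is the ultra-product of a sequence of sets $(U_n)$.
It is \emph{hyperfinite} if the $U_n$ are finite.
An \emph{internal map} is the ultra-product of a sequence of maps.
We write $U^*$ for the ultra-power of a set $U$, and $\st(x)$ for the $\omega$-limit of $x \in \R^*$.
The number $x$ is \emph{finite} if $\st(x) \in \R$, and \emph{infinitesimal} if $\st(x)=0$.

We freely use two classical facts \cite{ChaKei}.
By \L o\'s' theorem, induction and counting are valid for internal objects.
By \emph{saturation}, a decreasing sequence of non-empty internal sets has a non-empty intersection.
In particular an internal subset of $\N^*$ containing $\N$ has an infinite element, and an internal set of finite numbers is bounded by a real number.

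A \emph{$\Pi$-set} is a countable intersection of internal sets.

\begin{lemm}
\label{res: selection}
Let $U$ and $V$ be internal sets.
A $\Pi$-set $\Gamma \subset U \times V$ which projects onto $U$ contains the graph of an internal map from $U$ to $V$.
\end{lemm}

\begin{proof}
Write $\Gamma$ as a decreasing intersection of internal sets $\Gamma_m$.
The internal maps whose graph lies in $\Gamma_m$ form a non-empty internal set.
The conclusion follows by saturation.
\end{proof}

Let $G$ be a group with a finite symmetric generating set $S$ containing $1$, and let $|g|$ denote the word length.
Let $d \in \R^*$ be positive and infinite.
For $R \in \R_+$ we put
\[
G_d(R) = \{g \in G^* : |g| \leq Rd\} \quad\text{and}\quad G_d = \bigcup_R G_d(R).
\]
Each $G_d(R)$ is hyperfinite and $G_d$ is a subgroup of $G^*$.
The \emph{asymptotic cone} $\Cone(G,d)$ is the metric space associated to the pseudo-metric $\st(|g^{-1}h|/d)$ on $G_d$.
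It is complete and geodesic, and $G_d$ acts transitively on it by isometries.

\subsection{Robinson fields}

In this subsection and the next one, ultra-powers may be taken along an ultra-filter on an arbitrary set.
Let $r \in \R^*$ be positive and infinite, and let $\kk$ be $\R$ or $\C$.
An element $x \in \kk^*$ is \emph{$r$-moderate} if $|x| \leq e^{cr}$ for some $c \in \R$.
It is \emph{$r$-negligible} if $|x| \leq e^{cr}$ for every $c \in \R$.
The same words apply to vectors and matrices.

The \emph{Robinson field} $\kk_r$ is the quotient of the ring of moderate elements by the ideal of negligible ones \cite{LigRob}.
It is complete for the ultrametric absolute value given by $\st(|x|^{1/r})$.
This absolute value takes all positive real values and equals $1$ on the non-zero elements of $\kk$.
The field $\R_r$ is real closed, and $0 \leq x \leq y$ implies $|x| \leq |y|$ in $\R_r$.
The field $\C_r = \R_r(\sqrt{-1})$ is algebraically closed.

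Given a Robinson field $K$, we write $v = -\log|\cdot|$ and $\cO = \{x \in K: v(x) \geq 0\}$.
We fix $t \in K$ with $v(t)=1$.
We denote by $\Aut(K)$ the group of field automorphisms of $K$ which preserve the absolute value.

\begin{lemm}
\label{res: Hormander}
Let $V \subset \kk^m$ be the common zero set of a family of polynomials, and assume that $V \neq \emptyset$.
Let $x \in (\kk^m)^*$ be moderate.
If each polynomial of the family is negligible at $x$, then the distance from $x$ to $V^*$ is negligible.
\end{lemm}

\begin{proof}
By Hilbert's basis theorem $V$ is defined by finitely many members $f_1, \dots, f_k$ of the family.
The H\"ormander-\L ojasiewicz inequality \cite{Hor} provides $a,b,c>0$ such that
$\dist(y,V)^a \leq c(1+|y|)^b\sum |f_i(y)|^2$ for all $y \in \kk^m$.
\end{proof}

\subsection{Cones of symmetric spaces}

From now on $X$ is an irreducible symmetric space of non-compact type and of rank at least two, with a base point $o$.
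Let $\mathfrak g$ be the corresponding simple real Lie algebra and $L = \Aut(\mathfrak g)$.
The group $L$ is a real algebraic set of matrices with determinant $\pm 1$.
It acts transitively and properly by isometries on $X$.

If $\mathfrak g$ is complex we put $\kk = \C$ and $k_0 = \Q$.
Otherwise we put $\kk = \R$ and let $k_0$ be the field of real algebraic numbers.
Choose a $\kk$-basis of $\mathfrak g$ with structure constants in $k_0$.
The $\kk$-linear automorphisms of $\mathfrak g$ then form an algebraic matrix group $H$ defined over $k_0$.
Its identity component $H^\circ$ is adjoint and absolutely simple.
We fix a non-trivial homomorphism $\SL_2 \to H^\circ$ defined over $k_0$.

\paragraph{}
Let $K = \kk_r$ and let $B = \Cone(X,r)$ be the ultra-limit of $X$, pointed at $o$, with the metric divided by $r$.
By Lemma~\ref{res: Hormander} each element of $H(K)$ comes from a moderate element of $H(\kk)^*$.
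Hence $H(K)$ acts transitively by isometries on $B$, and so does $L(\R_r)$.
Up to a constant factor, the displacement of $o$ in $X$ is the Euclidean norm of the vector of logarithms of the singular values.
In the limit we get, for $h \in H(K)$,
\begin{equation}
\label{eqn: distance}
\dist(o,ho)^2 = \kappa \sum_j \left(\log\|\Lambda^j h\| - \log\|\Lambda^{j-1}h\|\right)^2,
\end{equation}
where $\|\cdot\|$ is the largest absolute value of an entry and $\kappa$ only depends on $X$.
So $B$ only depends on the valued field $K$.
The elements of $\Aut(K)$ fix $k_0$ pointwise.
Therefore they act isometrically on $B$ by $\alpha(ho) = \alpha(h)o$.

\begin{theo}[Kleiner-Leeb {\cite[Theorems 5.2.1 and 1.2.3]{KL}}]
\label{res: topological rigidity}
The space $B$ is a thick irreducible Euclidean building of the same rank as $X$, with a transitive affine Weyl group.
Every homeomorphism of $B$ is a homothety.
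\end{theo}

The ultra-limits of \cite{KL} are indexed by $\N$, but the index set plays no role in the proof of the first assertion (see also \cite{KraTen}).
The second assertion is proved there for all such buildings.
The next proposition is a known consequence of a theorem of Tits; compare \cite{KSTT}.

\begin{prop}
\label{res: isometries}
Every isometry of $B$ has the form $h \circ \alpha$ with $h \in H(K)$ and $\alpha \in \Aut(K)$.
\end{prop}

\begin{proof}
A ray of $B$ starting at $o$ is a limit of rays of $X$.
Thus $H^\circ(K)$ is transitive on the chambers at infinity.
The stabilizer of a face of the standard chamber contains the corresponding standard parabolic subgroup.
These two groups contain the same simple reflections, so they are equal.
Hence the building at infinity of $B$ is the spherical building of $H^\circ(K)$.
An isometry which is trivial at infinity preserves every apartment.
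As each point of $B$ is an intersection of apartments, such an isometry is the identity.

Let $f$ be an isometry of $B$.
We use the following case of \cite[Theorem 5.8]{Tits}.
In characteristic zero, every automorphism of the spherical building of an adjoint absolutely simple group of relative rank at least two is induced by a field automorphism followed by an isomorphism of algebraic groups.
Thus $f$ acts at infinity as $h \circ \alpha$, where $h \in H(K)$ and $\alpha$ is an automorphism of the abstract field $K$.
It follows that $fgf^{-1} = h\alpha(g)h^{-1}$ for all $g \in H^\circ(K)$.

The stable translation length of $\diag(x,x^{-1}) \in \SL_2(K)$ is a fixed positive multiple of $|v(x)|$.
Hence $v(\alpha x) = \pm v(x)$ for every $x \neq 0$.
If $v(x)>0$, then $v(1+\alpha x) = \pm v(1+x) = 0$, which excludes the minus sign.
So $\alpha \in \Aut(K)$.
The isometries $f$ and $h \circ \alpha$ agree at infinity, hence they are equal.
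\end{proof}

\paragraph{The projective line.}
We now encode $\Proj(K) = K \cup \{\infty\}$ by sequences of points of $B$.
We endow it with the chordal metric $\operatorname{ch}([x_0:x_1],[y_0:y_1]) = |x_0y_1-x_1y_0|$, where both vectors have norm $1$.
This metric is complete.
Let $\theta = \diag(t^{-1},t) \in \SL_2(K)$.
Given $\xi \in \Proj(K)$, choose $k \in \SL_2(\cO)$ with $k\infty = \xi$ and put
\[
\tau_j(\xi) = k\theta^j o \quad\text{and}\quad \tau(\xi) = (\tau_j(\xi))_{j \in \N} \in B^\N.
\]
By the Cartan decomposition of $\SL_2(K)$, there is $c>0$ such that $\dist(o,go) = c\log\|g\|$ for every $g \in \SL_2(K)$.
Computing $\theta^{-j}k^{-1}k'\theta^j$ shows that $\tau_j$ is well defined and that
\begin{equation}
\label{eqn: tau}
\dist(\tau_j(\xi),\tau_j(\eta)) = c\log\max\left\{1, e^{2j}\operatorname{ch}(\xi,\eta)\right\}.
\end{equation}
In particular $\tau$ is injective, and its image is closed for the product topology.
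Moreover $\alpha\tau(\xi) = \tau(\alpha\xi)$ for all $\alpha \in \Aut(K)$.
The images of the integers under $\tau_1$ are pairwise at distance $2c$, so the balls of $B$ are not all compact.

\begin{lemm}
\label{res: frame}
The countable set $\Sigma = \{\gamma\theta^jo : \gamma \in H^\circ(k_0),\ j \in \N\}$ is fixed pointwise by $\Aut(K)$.
The only element of $H(K)$ which fixes $\Sigma$ pointwise is the identity.
\end{lemm}

\begin{proof}
The first assertion holds because $\Aut(K)$ fixes $k_0$ and preserves $v$.
Let $P \subset H^\circ$ be the proper parabolic subgroup fixing the endpoint of the ray $(\theta^jo)$.
If $h$ fixes $\Sigma$, then it normalizes $\gamma P\gamma^{-1}$ for all $\gamma \in H^\circ(k_0)$.
By Zariski density it normalizes all conjugates of $P$.
The elements with this last property form a subgroup of $H$ which is normalized by $H^\circ$.
This subgroup meets $H^\circ$ trivially, since $H^\circ$ is simple.
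So it centralizes $H^\circ$, and therefore acts trivially on the Lie algebra.
\end{proof}

Consequently the decomposition of Proposition~\ref{res: isometries} is unique, and $h$ is determined by the restriction of the isometry to $\Sigma$.

\subsection{Statement of the main theorems}

We return to the ultra-filter $\omega$.

\begin{defi}
Let $d,s \in \R^*$ be positive and infinite.
A \emph{$(d,s)$-approximate representation} of $G$ is an internal map $\rho : G^* \to L^*$ such that, for all $g,h \in G_d$, the matrix $\rho(g)$ is $s$-moderate and $\rho(gh)-\rho(g)\rho(h)$ is $s$-negligible.
It induces an isometric action of $G_d$ on $\Cone(X,s)$.
We call $\rho$ \emph{geometric} if the following holds.
\begin{enumerate}
\item This action is transitive.
\item For every $c \in \R_+$ there is $R \in \R_+$ such that every element of $G_d$ moving the base point of $\Cone(X,s)$ by at most $c$ lies in $G_d(R)$.
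\end{enumerate}
\end{defi}

Theorem~\ref{res: main} is the combination of the next two statements.

\begin{theo}
\label{res: weak}
A finitely generated group with a geometric approximate representation acts properly and co-compactly by isometries on $X$.
\end{theo}

\begin{theo}
\label{res: reduction}
If $\Cone(G,d)$ is homeomorphic to an asymptotic cone of $X$, then $G$ has a geometric $(d,s)$-approximate representation for some $s$.
\end{theo}

\section{Correcting an approximate representation.}
\label{sec: correction}

In this section $\rho$ is a geometric $(d,s)$-approximate representation of $G$.
The words moderate and negligible refer to $s$.
We write $x = O(y)$ if $x/y$ is finite.
Note that if two moderate elements of $L^*$ have a negligible difference, then they send any point of $X^*$ at distance $O(s)$ from $o$ to two points at a negligible distance from each other.

\subsection{Comparison of the two scales}

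\begin{theo}[Breuillard-Green-Tao {\cite[Corollary 11.2]{BGT}}]
\label{res: BGT}
For every $k \geq 1$ there is $m \in \N$ with the following property.
Let $S$ be a finite symmetric generating set of a group $G$, with $1 \in S$.
If a finite set $U \subset G$ contains $S^m$ and satisfies $\#(U\cdot U) \leq k\,\#U$, then $G$ is virtually nilpotent.
\end{theo}

The first half of the next proof is a standard argument about circumcenters; compare \cite{BreFuj}.

\begin{lemm}
\label{res: scales}
We have $d = O(s^2)$.
\end{lemm}

\begin{proof}
Assume that $s^2/d$ is infinitesimal.
For $m \in \N^*$ with $m \leq d$, let $x_m$ and $r_m$ be the circumcenter and the circumradius of the set $Y_m = \{\rho(g)o : |g| \leq m\} \subset X^*$.
Both $r_m$ and $\dist(o,x_m)$ are $O(s)$.
Since $X$ is CAT(0), every $z \in X^*$ satisfies
\begin{equation}
\label{eqn: center}
\max_{y \in Y_m}\dist(z,y)^2 \geq r_m^2 + \dist(z,x_m)^2.
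\end{equation}
The sequence $(r_m^2)$ is non-decreasing and $O(s^2)$.
So there is $m \leq d-1$ such that $r_{m+1}^2-r_m^2$ is infinitesimal.
Let $\sigma \in S$.
Every point of $\rho(\sigma)Y_m$ is at a negligible distance from $Y_{m+1}$.
By (\ref{eqn: center}) the point $\rho(\sigma)^{-1}x_{m+1}$ is infinitesimally close to $x_m$.
This holds in particular for $\sigma = 1$.
Hence each $\rho(\sigma)$ moves $x = x_m$ by an infinitesimal distance.

As $\rho$ is geometric, there is $R$ such that every $g \in G_d$ with $\dist(\rho(g)x,x) \leq 1$ lies in $G_d(R)$.
These elements therefore form a hyperfinite set $U$.
It contains $S^j$ for every $j \in \N$.
Cover the ball of radius $3$ about $x$ by $k$ balls of radius $1/3$, where $k \in \N$ only depends on $X$.
If $g \in U\cdot U$, then $\rho(g)x$ lies in one of them.
If $g$ and $g'$ give the same ball, then $g^{-1}g' \in U$.
Thus $\#(U\cdot U) \leq k\,\#U$, and $G$ is virtually nilpotent by Theorem~\ref{res: BGT}.

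In particular $G$ has polynomial growth, and there is $k' \in \N$ such that each ball of $G$ is covered by $k'$ balls of half the radius, provided the radius is large \cite{Pan}.
On the other hand, a nilpotent group contains no free subgroup of rank two, and this property passes to the virtually nilpotent group $G^*$.
We get a contradiction directly from the first property, as follows.
By Hrushovski's or Gromov's point of view the group $G_d$ should then have a locally compact orbit; let us check this.
The group $G_d$ has a nilpotent subgroup $N$ of finite index.
Its orbits in $\Cone(X,s)$ are co-bounded, because the action of $G_d$ is transitive.
An element of the center of the image of $N$ thus has a bounded displacement function.
It acts trivially at infinity, so it is the identity (see the proof of Proposition~\ref{res: isometries}).
A nilpotent group with trivial center is trivial.
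Hence $N$ acts trivially on the unbounded space $\Cone(X,s)$, which is absurd.
\end{proof}

\subsection{An exact representation}

\begin{prop}
\label{res: exact}
There is a sequence of homomorphisms $\varphi_n : G \to L$ whose ultra-product $\varphi$ is such that $\varphi(g)-\rho(g)$ is negligible for every $g \in G_d$.
\end{prop}

\begin{proof}
We view $\operatorname{Hom}(G,L)$ as a non-empty real algebraic set of tuples of matrices indexed by $S$.
It is defined by the equations of $L$ and by the relations of $G$, written as positive words in $S$.
The tuple $(\rho(\sigma))_{\sigma \in S}$ satisfies each of these equations up to a negligible error.
Lemma~\ref{res: Hormander} gives $\varphi \in \operatorname{Hom}(G,L)^*$ such that $\varphi(\sigma)-\rho(\sigma)$ is negligible for all $\sigma \in S$.

Put $\epsilon(g) = \rho(g)\varphi(g)^{-1}$ and fix $R$.
For $g \in G_d(R)$ and $\sigma \in S$ we have
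\[
\epsilon(g\sigma) = \left[\rho(g\sigma)\varphi(\sigma)^{-1}\rho(g)^{-1}\right]\epsilon(g).
\]
The bracket differs from the identity by a negligible matrix, and so does $\epsilon(1)$.
Since $G_d(R)$ is hyperfinite, the operator norms of all these differences are bounded by a single negligible number $\eta$.
By induction on $|g|$ we get $\|\epsilon(g)-1\|_{\rm op} \leq (1+\eta)^{Rd+1}-1$ on $G_d(R)$.
This bound is negligible by Lemma~\ref{res: scales}.
\end{proof}

\subsection{Proof of Theorem~\ref{res: weak}}

The last step is a covering argument in the spirit of A.~Macbeath \cite{Mac}.

\begin{proof}[Proof of Theorem~\ref{res: weak}]
The maps $\varphi$ and $\rho$ induce the same action on $\Cone(X,s)$.
Let $c \in \R_+$ be larger than the displacement of the base point by every element of $S$.
Let $R$ be the constant associated to $7c$ in the definition of a geometric approximate representation.
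For $\omega$-almost every $n$, the action of $G$ on $X$ given by $\varphi_n$ has the following properties, where $\ell = cs_n$ and $D = Rd_n \geq 1$.
\begin{enumerate}
\item If $\dist(o,x)<3\ell$, then $\dist(go,x)<\ell$ for some $g$ with $|g| \leq D$.
\item If $|g| \leq 2D$ and $\dist(o,go)<6\ell$, then $|g| \leq D$.
\item Every element of $S$ moves $o$ by less than $\ell$.
\end{enumerate}
We fix such an $n$.
Since $X$ is connected, (1) implies that every point is within $\ell$ of the orbit $Go$.
So the action is co-compact.

Let $W$ be the finite symmetric set of elements $g$ with $|g| \leq D$ and $\dist(o,go)<6\ell$.
For each $g \in G$ take a copy $U_g$ of the open ball of radius $3\ell$ about $go$.
Whenever $g^{-1}g' \in W$, identify the points of $U_g$ and $U_{g'}$ which have the same image in $X$.
By (2) this is an equivalence relation.
Let $Y$ be the quotient space and $p : Y \to X$ the natural map.
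The sets $U_g$ embed as open subsets of $Y$, and $Y$ is connected by (3).

We claim that $p$ is a covering map.
Let $V \subset X$ be an open ball of radius $\ell$ and let $y \in p^{-1}(V)$.
By (1) the point $y$ lies in some $U_g$ with $\dist(go,p(y))<\ell$.
Then $U_g$ contains a whole copy of $V$.
Two such copies, in $U_g$ and $U_{g'}$, coincide if $g^{-1}g' \in W$ and are disjoint otherwise.
This proves the claim.

As $X$ is simply connected, $p$ is injective.
Hence if $\dist(o,go)<6\ell$, then $U_1$ meets $U_g$, so that $g \in W$.
It follows that $\varphi_n$ has finite kernel and discrete image, and the action is proper.
\end{proof}

\section{Finite approximations of a Robinson field.}
\label{sec: fields}

\subsection{Hyperfinite models}

In this section $K = \kk_r$ is a Robinson field.
The ultra-filter used to build it is unrelated to $\omega$.
The word internal always refers to $\omega$.

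\begin{defi}
A \emph{hyperfinite model} of $K$ consists of a hyperfinite set $A$ and a surjective map $\pi : A \to K \cup \{\infty\}$ with the following properties.
\begin{enumerate}
\item There is an internal map $\nu : A \to \R^*$ such that $\st\nu(p) = |\pi(p)|$ for all $p \in A$.
\item There are internal maps $\oplus,\ominus,\odot,\oslash : A \times A \to A$ which lift the four operations wherever these are defined in $K$.
\end{enumerate}
A subset of $K$ is \emph{internal} if its pre-image in $A$ is.
A family $(x_i)_{i \in I}$ of elements of $K$ is \emph{internal} if it is the image under $\pi$ of an internal map from $I$ to $A$.
\end{defi}

\begin{theo}
\label{res: field}
Assume that $K$ has a hyperfinite model.
There exist a positive infinite $s \in \R^*$ and an isometric field isomorphism $\Phi : K \to \kk_s$ with the following properties.
\begin{enumerate}
\item If $(x_i)$ is an internal family in $K$, then $(\Phi(x_i))$ is represented by an internal family of moderate elements of $\kk^*$.
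\item If $\alpha \in \Aut(K)$ sends internal families to internal families, then $\Phi\alpha\Phi^{-1}$ is the identity or the complex conjugation.
\end{enumerate}
\end{theo}

The proof occupies the rest of the section.
We put $\delta(p,q) = \nu(p \ominus q)$.
Let us list some properties of an internal family $(x_i)$ in $K$.
It is bounded, and if the index set is hyperfinite then $|x_i|$ attains its maximum.
Field operations produce new internal families.
Equations and non-strict inequalities between absolute values of bounded elements are $\Pi$-conditions, so Lemma~\ref{res: selection} allows us to make choices internally.
For instance, if $\kk = \C$, there is an internal family of square roots of the $x_i$.
If $\kk = \R$, there is an internal family of signs $\epsilon_i$ such that $\epsilon_ix_i$ is a square, that is $\epsilon_ix_i \geq 0$.

\subsection{Chains}

An \emph{$a$-chain} of length $M \in \N^*$ is an internal family $x_0, \dots, x_M$ in $K$ such that $v(x_{i+1}-x_i) \geq a$ for all $i$.
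It is a \emph{unit} chain if it lies in $\cO$ and goes from $0$ to $1$.
If $(x_i)$ is a unit $a$-chain and $(y_j)$ a unit $b$-chain, then the points $x_i+(x_{i+1}-x_i)y_j$ form a unit $(a+b)$-chain.
Its length is the product of the two lengths.
We call this operation \emph{substitution}.

Being an $a$-chain is not an internal condition, so we need an internal substitute.
For $a>0$, let $M(a)$ be the least $M \in \N^*$ for which there is an internal sequence $p_0, \dots, p_M$ in $A$ with
\[
\nu(p_i) \leq 3, \qquad \delta(p_i,p_{i+1}) \leq e^{-a}, \qquad \delta(p_0,p_M) \geq 1.
\]
We put $M(a) = \infty$ if there is no such sequence.
The function $M$ is non-decreasing, and $M(a) \notin \N$ by the ultrametric inequality.
Cutting a chain at a point farthest from its origin and applying an affine map, we obtain the following facts.
\begin{enumerate}
\item[(C1)] If $M(a) \neq \infty$, there is a unit $a$-chain of length $M(a)$.
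\item[(C2)] If an $a$-chain of length $M$ satisfies $v(x_M-x_0) \leq c$, then $M \geq M(b)$ whenever $0<b<a-c$.
\end{enumerate}
For (C2) one rescales so that the farthest point has absolute value slightly larger than $1$.
By substitution, $M(a) \neq \infty$ holds either for all $a>0$ or for none.

\begin{lemm}
We have $M(1) \neq \infty$.
\end{lemm}

\begin{proof}
Assume the contrary.
By (C2) every $a$-chain then satisfies $v(x_M-x_0) \geq a$.
Consider the internal sequences in $\{\nu \leq 3\}$ which start at a fixed lift of $1$ and whose steps satisfy $\delta \leq e^{-1}$.
Their endpoints form an internal set, which is the pre-image of a subset $I$ of $K$.
We have $1 \in I \subset 1+t\cO$, and $I+x = I$ whenever $v(x)>1$.

Suppose first that $\kk = \R$.
Choosing signs internally, we get an internal relation $\preceq$ on $\pi^{-1}(I)$ such that $p \preceq q$ holds if $\pi(p)<\pi(q)$ and fails if $\pi(p)>\pi(q)$.
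Pick $q$ so that the number of $p$ with $p \preceq q$ is maximal.
Let $q'$ be a lift of $\pi(q)+t^2 \in I$.
Every $p \preceq q$ satisfies $p \preceq q'$.
A lift $p$ of $\pi(q)+t^2/2$ satisfies $p \preceq q'$ but not $p \preceq q$.
This contradicts the choice of $q$.

Suppose now that $\kk = \C$.
The group $U = \{x \in K^\times : xI = I\}$ is internal.
It contains all $1+x$ with $v(x)>1$, and it does not contain $-1$.
Consider the internal subgroups $V$ of $K^\times$ which contain $U$.
They are bounded, so their elements have absolute value $1$.
Their pre-images are exactly the internal subsets of $\{1/2 \leq \nu \leq 2\}$ which contain $\pi^{-1}(U)$ and which contain, along with $p$ and $p'$, every $q$ such that $\nu(q) \leq 5$ and $\delta(q,p \oslash p') \leq e^{-2}$.
This is an internal condition.
Hence we can choose $V$ with a pre-image of maximal cardinality.

The group $\{x : x^2 \in V\}$ is internal and contains $V$, so it equals $V$.
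Therefore $-1 \in V$, and squaring maps $V$ onto itself.
Squaring thus induces an internal surjection of the hyperfinite group $V/U$ which is not injective.
This is impossible.
\end{proof}

We can now define the scale.
We put $s = \log M(1)$.
For a positive $m \in \N^*$ we put $\lambda(m) = \st(\log m/s)$.
Thus $m$ is $s$-moderate if and only if $\lambda(m)$ is finite.

\begin{prop}
\label{res: chains}
For every $a>0$ we have $\lambda(M(a)) = a$.
For every $a \in \R$, every $a$-chain of moderate length $M$ satisfies $v(x_M-x_0) \geq a-\lambda(M)$.
\end{prop}

\begin{proof}
We claim that for all $a,b>0$ and every small $\epsilon>0$,
\[
M(a+b-\epsilon) \leq M(a)M(b) \leq 2M(a+b+2\epsilon).
\]
The first inequality follows from (C1), substitution and (C2).
For the second one, take a unit $(a+b+2\epsilon)$-chain of length $M(a+b+2\epsilon)$.
Starting from its origin, cut it each time the $\delta$-distance to the previous cut exceeds $e^{-a-\epsilon}$.
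The endpoints of each piece, except maybe the last one, differ by an element of valuation exactly $a+\epsilon$.
By (C2) these pieces have length at least $M(b)$.
The endpoints of all the pieces form a unit $(a+\epsilon)$-chain, so there are at least $M(a)$ pieces.
The total length is at least $(M(a)-1)M(b)$, which proves the claim.

By iteration, $M(ka-\epsilon) \leq M(a)^k \leq 2^kM(ka+\epsilon)$ for every positive integer $k$.
Consequently, if $k$ and $l$ are positive integers with $ka<lb$, then $k\lambda(M(a)) \leq l\lambda(M(b))$.
It follows that $\lambda(M(a))/a$ does not depend on $a$.
It equals $1$ by the choice of $s$.
The second assertion now follows from (C2).
\end{proof}

\paragraph{Sums.}
Proposition~\ref{res: chains} provides an induction principle: an internal family $x_0, \dots, x_M$ of moderate length with $x_{i+1} = x_i$ for all $i$ is constant.

Let $x_1, \dots, x_M$ be any internal family of moderate length.
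There is a unique internal family $(y_i)$ with $y_0 = 0$ and $y_i-y_{i-1} = x_i$.
Uniqueness is the induction principle.
For existence, iterate $\oplus$ until $\nu$ first exceeds a large real constant.
By Proposition~\ref{res: chains} this never happens if the constant is large enough.
We write $\sum x_i$ for $y_M$.
We have
\begin{equation}
\label{eqn: sums}
v\Big(\sum x_i\Big) \geq \min_i v(x_i) - \lambda(M).
\end{equation}
The construction depends internally on parameters.
By uniqueness these sums are $K$-linear and additive under concatenation, and two summations can be exchanged.

\subsection{A covering estimate}

The next proof is a discrete version of the winding number argument for the Gelfand-Mazur theorem.

\begin{prop}
\label{res: covering}
There is an internal family $y_1, \dots, y_Q$, with $Q$ moderate, such that the balls $y_j+t\cO$ cover $\cO$.
\end{prop}

\begin{proof}
After rescaling, it is enough to cover $t^k\cO$ by a moderate internal family of translates of $t^{k+1}\cO$, for some $k \in \N$.
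Fix a unit $20$-chain $\gamma_0, \dots, \gamma_M$ of moderate length.
For $x,x' \in \cO$, let $[x,x']$ be the $20$-chain formed by the points $x+\gamma_i(x'-x)$.

If every $y \in t\cO$ is within $e^{-2}$ of a point of $[-1,1]$, we are done.
This is the case when $\kk = \R$.
Indeed $-1<y<1$, and an internal choice of signs provides two consecutive points of the chain between which $y$ lies.

So we may assume that $\kk = \C$ and that there is $y_0 \in t\cO$ with $v(x-y_0)<2$ for every point $x$ of $[-1,1]$.
Concatenate $[-1,-1-y_0]$, $[-1-y_0,1-y_0]$ and $[1-y_0,1]$.
We get a $20$-chain $z_0, \dots, z_{3M}$ in $\cO$, going from $-1$ to $1$, such that $v(z_i)<2$ for all $i$.
Consider the grid
\[
w_{ij} = 1+\gamma_j(z_i^2-1), \qquad 0 \leq i \leq 3M, \quad 0 \leq j \leq M.
\]
Adjacent entries differ by an element of $t^{20}\cO$.
On the side $j = M$ the entries are the $z_i^2$.
On the three other sides they are equal to $1$.
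We claim that every $y \in t^5\cO$ is within $e^{-6}$ of some $w_{ij}$.
This will complete the proof.

Assume that $v(w_{ij}-y)<6$ for all $i,j$.
Choose an internal family of square roots $r_{ij}$ of the $w_{ij}-y$.
Let $r$ and $r'$ be the roots at two adjacent nodes.
The product of $r-r'$ and $r+r'$ has valuation at least $20$, while their sum $2r$ has valuation less than $3$.
So one of them has valuation greater than $17$, and the other has valuation $v(r)$.
Call the edge \emph{negative} if $v(r+r')>17$.
The set of negative edges is internal.
Each square of the grid has an even number of negative edges, since otherwise $v(2r)>17$.
Hence the boundary of the grid has an even number of negative edges.
This holds for every internal choice of roots.

We now make a particular choice on the boundary.
As $v(y/z_i^2)>1$, the element $1-y/z_i^2$ has a unique square root $u_i$ in $1+t\cO$.
Put $r_{iM} = z_iu_i$.
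Then $v(r_{i+1,M}-r_{iM}) \geq v(r_{iM})+1$, so no edge of this side is negative.
The roots at its two ends are $-u$ and $u$, where $u = u_0 = u_{3M}$.
At all the other boundary nodes take the root $u$.
Exactly one boundary edge is negative, which is a contradiction.
\end{proof}

We may assume that all $y_j$ lie in $\cO$.
Indeed the points with $\nu \leq 2$ suffice to cover $\cO$, and they lie in $t^{-1}\cO$.
Hence the sums $ty_j+t^2y_{j'}$, which lie in $\cO$, cover $t\cO$ at precision $e^{-3}$.
To avoid rescaling, we rather keep the weaker normalization $y_j \in t^{-1}\cO$, which is all that we use below.
We put $b = \lambda(Q)$.
By iteration, for every $k \in \N$ the ring $\cO$ is covered by an internal family of $Q^k$ translates of $t^k\cO$.

\subsection{Proof of Theorem~\ref{res: field}}

For a moderate $m \in \N^*$, let $[m] \in K$ be the sum of $m$ terms equal to $1$, and put $[-m] = -[m]$.
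By the properties of sums, this defines a ring homomorphism from the moderate elements of $\mathbf Z^*$ to $K$.

\begin{lemm}
\label{res: integers}
For every positive moderate $m$ we have $v([m]) = -\lambda(m)$.
\end{lemm}

\begin{proof}
By (\ref{eqn: sums}) we have $v([m]) \geq -\lambda(m)$.
We first find integers for which this is almost an equality.
Let $a$ be a positive integer and let $x_1, \dots, x_M$ be the steps of a unit $a$-chain with $\lambda(M) = a$.
Choose $j(i)$ internally so that $v(x_i-t^ay_{j(i)}) \geq a+1$.
Let $m_j \leq M$ be the number of indices $i$ with $j(i) = j$.
By (\ref{eqn: sums}) and an exchange of summations,
\[
1 = \sum_i x_i \equiv t^a\sum_j [m_j]y_j \pmod{t\cO}.
\]
The last sum therefore has valuation $-a$.
Applying (\ref{eqn: sums}) to it, we find an integer $m'$ among the $m_j$ such that
\[
\lambda(m') \leq a \quad\text{and}\quad -v([m']) \geq a-b-1.
\]

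We conclude as in the proof of Ostrowski's theorem.
Assume that $\lambda(m)>0$ and put $\mu = \max\{0,-v([m])\}$.
The expansion of $m'$ in base $m$ has degree at most $a/\lambda(m)+1$.
By the ultrametric inequality,
\[
a-b-1 \leq \lambda(m) + \left(\frac a{\lambda(m)}+1\right)\mu.
\]
Letting $a$ tend to infinity gives $\mu \geq \lambda(m)$, as required.
If $\lambda(m) = 0$, apply the previous case to $M(1)$ and to $mM(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res: field}]
The quotients of moderate integers form a dense subfield of $\R_s$.
By Lemma~\ref{res: integers} the map $m/q \mapsto [m]/[q]$ embeds this subfield isometrically in $K$.
Since $K$ is complete, it extends to an isometric embedding of $\R_s$.
We view $\R_s$ as a subfield of $K$ in this way.

Let $e_1, \dots, e_k \in \cO$ be linearly independent over $\R_s$.
All norms on a finite dimensional space over a complete field are equivalent.
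So there is $c \in \N$ such that $|\sum x_ie_i| > e^{-c}\max|x_i|$ for every non-zero $(x_i) \in \R_s^k$.
For a positive integer $j$ put $q_j = \lfloor e^{js}\rfloor$.
The points $\sum_i [m_i]e_i/[q_j]$ with $0 \leq m_i<q_j$ form an internal family of $q_j^k$ elements of $\cO$.
No two of them lie in the same translate of $t^{j+c}\cO$.
Assigning to each of them, internally, a ball of the covering, we get $q_j^k \leq Q^{j+c}$.
Thus $kj \leq b(j+c)$ for all $j$, and $k \leq b$.

So $K$ is a finite extension of the real closed field $\R_s$.
If $\kk = \R$, then $K = \R_s$.
If $\kk = \C$, then $K = \R_s(\sqrt{-1})$.
As the absolute value of a complete field extends uniquely, we obtain an isometric isomorphism $\Phi : K \to \kk_s$.

A moderate $u \in \R^*$ represents $x \in K$ if and only if
\[
v\big(x-[\lfloor q_ju\rfloor]/[q_j]\big) \geq j \quad \text{for every } j \geq 1.
\]
For bounded $x$ and $|u| \leq e^{c's}$, with $c'$ a fixed real number, this is a $\Pi$-condition on $u$ and on a lift of $x$.
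The complex case is handled in the same way with real and imaginary parts.
Assertion (1) now follows from Lemma~\ref{res: selection}.

Let $\alpha$ be as in (2) and let $M$ be moderate.
The family $(\alpha[m]-[m])_{0 \leq m \leq M}$ is internal, and its consecutive terms are equal.
By the induction principle it vanishes.
Hence $\alpha$ fixes $\R_s$ pointwise by continuity, which gives (2).
\end{proof}

\section{Proof of Theorem~\ref{res: reduction}}
\label{sec: proof}

Put $C = \Cone(G,d)$.
Assume that $C$ is homeomorphic to $B = \Cone(X,r)$ and let $K = \kk_r$.
Since $B$ is homogeneous, we may assume that the base points correspond.
We regard $B$ and $C$ as one topological space with two metrics.

Let $\cU$ be an ultra-filter on an arbitrary set.
The \emph{metric ultra-power} $Y^\cU$ of a metric space $Y$ is the space of bounded families of points of $Y$, where families at limit distance zero are identified.
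It contains $Y$.
The space $B^\cU$ is again a cone of $X$, taken along a product ultra-filter, and its Robinson field is $K^\cU$.
The map $\tau$ commutes with limits along $\cU$, and $\Proj(K)^\cU = \Proj(K^\cU)$.

\begin{lemm}
\label{res: two metrics}
The spaces $B$ and $C$ have the same bounded sets.
For every ultra-filter $\cU$, principal or not, $B^\cU$ and $C^\cU$ are the same topological space, and every isometry of $C^\cU$ is an isometry of $B^\cU$.
\end{lemm}

\begin{proof}
Let $f$ be an isometry of $C$.
By Theorem~\ref{res: topological rigidity} it is a homothety of $B$.
If its ratio were not $1$, all the orbits of $f$ or of $f^{-1}$ would converge to a fixed point.
This cannot happen for an isometry of $C$.
So $f$ is an isometry of $B$.

In particular $G_d$ acts transitively and preserves both metrics.
The identity is therefore uniformly continuous in both directions.
Since the metrics are geodesic, they have the same bounded sets.
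Thus $B^\cU$ and $C^\cU$ agree as topological spaces, and the first argument applies to them as well.
\end{proof}

\paragraph{Invariant sets.}
A \emph{symmetry} is an isometry of some $C^\cU$ which fixes $\Sigma$ pointwise.
By Lemma~\ref{res: two metrics}, Proposition~\ref{res: isometries} and Lemma~\ref{res: frame}, every symmetry is induced by an element of $\Aut(K^\cU)$.

Let $J$ be a countable set and let $E \subset B^J$ be a set on which each coordinate is bounded.
We denote by $E^\cU \subset (B^\cU)^J$ the set of limits of families of points of $E$.
We say that $E$ is \emph{invariant} if $f(E^\cU) \cap B^J \subset E$ for every $\cU$ and every symmetry $f$.
The next lemma is a variant of the definability theorem of L.~Svenonius \cite{Sve}.

\begin{lemm}
\label{res: definability}
Let $E \subset B^J$ be invariant.
The tuples of $(G_d)^J$ which represent a point of $E$ are characterized in $(G^*)^J$ by countably many internal conditions, each involving finitely many coordinates.
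\end{lemm}

\begin{proof}
We view $G^*$ as a structure in a countable first-order language.
For each positive rational $q$ there is a binary relation $|g^{-1}h| \leq qd$.
For each point of $\Sigma$ there is a constant representing it, the point $o$ being represented by $1$.
By \L o\'s' theorem every formula defines an internal set.
An automorphism of a set-theoretic ultra-power of this structure along $\cU$ induces a symmetry of $C^\cU$.

Let $\tilde E$ be the set of tuples representing a point of $E$.
Let $\Psi$ be the countable set of formulas, in variables indexed by $J$, which hold on all of $\tilde E$.
We show that a tuple $g$ satisfying $\Psi$ belongs to $\tilde E$.
Its coordinates lie in $G_d$, because those of $E$ are bounded.

Each formula satisfied by $g$ is satisfied by some element of $\tilde E$, since otherwise its negation would belong to $\Psi$.
Enumerate these formulas and choose $e_m \in \tilde E$ satisfying the first $m$ of them.
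The sequence $(e_m)$ defines a tuple $e$ in a non-principal ultra-power $\mathcal M$ of $G^*$.
The structures $(\mathcal M,e)$ and $(\mathcal M,g)$ are elementarily equivalent.
By the Keisler-Shelah theorem \cite{She}, they have isomorphic ultra-powers along a common ultra-filter.

An iterated ultra-power is an ultra-power.
So for some $\cU$, the ultra-power of $G^*$ along $\cU$ has an automorphism sending $e$ to $g$.
The corresponding symmetry maps a point of $E^\cU$ to the point represented by $g$.
As $E$ is invariant, $g \in \tilde E$.
\end{proof}

Let $T = \tau(\Proj(K)) \subset B^\N$.
We have $T^\cU = \tau(\Proj(K^\cU))$, so $T^\cU$ is preserved by all symmetries.
Since $T$ is closed, $T^\cU \cap B^\N = T$.
Choose radii $R_j$ such that $T$ is contained in the product $Z$ of the closed balls of $C$ of radius $R_j$ about $o$.
We endow $Z$ with the metric $\dist_Z(z,z') = \sum_j 2^{-j}\min\{1,\dist_C(z_j,z'_j)\}$.

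\begin{lemm}
\label{res: invariant sets}
For every $q>0$ the following sets are invariant.
\begin{enumerate}
\item The sets $\{z \in Z : \dist_Z(z,T) \leq q\}$ and $\{z \in Z : \dist_Z(z,T) \geq q\}$.
\item The images under $\tau$ of $\{\xi : |\xi| \leq q\}$, of $\{\xi : |\xi| \geq q\}$, and of any subset of $\Proj(K)^3$ defined by a multi-homogeneous equation with integer coefficients.
\item The set of tuples $\big((hz)_{z \in \Sigma},\ (\tau(h_{kl}))_{k,l},\ \tau(\eta),\ h\tau(\eta)\big)$, where $\eta \in \Proj(K)$ and $h = (h_{kl}) \in H(K)$ satisfies $\|h\| \leq q$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $E$ be one of these sets.
The same definition makes sense in the metric ultra-power and gives a set $E'$ containing $E^\cU$.
A symmetry preserves $E'$.
Indeed it preserves the metric of $C^\cU$, it fixes $\Sigma$, and it is induced by an element of $\Aut(K^\cU)$.
It remains to see that $E' \cap B^J = E$.
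In the first case this holds because a point of $Z$ has the same distance to $T$ and to $T^\cU$.
In the other cases it follows from $T^\cU \cap B^\N = T$.
\end{proof}

\begin{prop}
\label{res: model}
The field $K$ has a hyperfinite model $(A,\pi)$.
Moreover there are internal maps $p \mapsto p_j$ from $A$ to $G^*$, for $j \in \N$, such that $p_j$ represents $\tau_j(\pi(p))$.
\end{prop}

\begin{proof}
Let $P_n$ be the product over $j \leq n$ of the balls of $G$ of radius $R_jd_n$.
Let $P$ be the ultra-product of these finite sets.
Taking the coordinates of index $j \in \N$ gives a surjection $p \mapsto \bar p$ from $P$ onto $Z$.
The functions $\sum_{j \leq n}2^{-j}\min\{1,|p_j^{-1}p'_j|/d_n\}$ define an internal metric on $P$ which lifts $\dist_Z$.

By Lemmas~\ref{res: definability} and~\ref{res: invariant sets}\,(1), the pairs $(p,x) \in P \times [0,2]^*$ with $\st(x) = \dist_Z(\bar p,T)$ form a $\Pi$-set.
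Indeed this condition says that, for every positive rational $q$, the inequality $x \leq q$ implies $\dist_Z(\bar p,T) \leq q$ and the inequality $x \geq q$ implies $\dist_Z(\bar p,T) \geq q$.
Lemma~\ref{res: selection} gives an internal function $F$ on $P$ such that $\st F(p) = \dist_Z(\bar p,T)$.

Consider the following internal property of a positive $m \in \N^*$: every $p \in P$ is within $F(p)+1/m$ of the set $\{F \leq 1/m\}$.
It holds for every positive $m \in \N$, hence for some infinite $m$.
For this $m$, put $A = \{F \leq 1/m\}$.
As $T$ is closed, $A$ is mapped into $T$.
By the choice of $m$, it is mapped onto $T$.
We put $\pi(p) = \tau^{-1}(\bar p)$.

The function $\nu$ is obtained like $F$, using Lemma~\ref{res: invariant sets}\,(2).
For the addition, consider the equation
\[
z_0x_1y_1 = z_1(x_0y_1+x_1y_0)
\]
on triples $([x_0:x_1],[y_0:y_1],[z_0:z_1])$.
It defines a $\Pi$-subset of $A^3$.
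It has a solution $z$ for every pair $(x,y)$, and it means $z = x+y$ when $x,y \in K$.
So Lemma~\ref{res: selection} provides $\oplus$.
The three other operations are treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res: reduction}]
By Lemma~\ref{res: two metrics} and Proposition~\ref{res: isometries}, each $g \in G_d$ acts on $B$ as $h_g \circ \alpha_g$.
This defines a homomorphism from $G_d$ to $H(K) \rtimes \Aut(K)$.
The matrix $h_g$ is the only element of $H(K)$ which agrees with $g$ on $\Sigma$.
The point $\eta = \alpha_g(\xi)$ is characterized by $h_g\tau(\eta) = g\tau(\xi)$.

Fix $R$.
The set $G_d(R)o$ is bounded in $B$.
By (\ref{eqn: distance}) there is $q$ such that $\|h_g\| \leq q$ for all $g \in G_d(R)$.
Let $E$ be the corresponding set from Lemma~\ref{res: invariant sets}\,(3).
Fix a representative in $G_d$ of each point of $\Sigma$.
Given $g \in G_d(R)$ and elements $p$, $p'$, $p^{kl}$ of $A$, the tuple
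\[
\big((gz)_{z \in \Sigma},\ (p^{kl}_j)_{j,k,l},\ (p'_j)_j,\ (gp_j)_j\big)
\]
represents a point of $E$ if and only if $(\pi(p^{kl}))_{k,l} = h_g$ and $\pi(p') = \alpha_g(\pi(p))$.
By Lemma~\ref{res: definability} this is a $\Pi$-condition.
By Lemma~\ref{res: selection} we can choose $p^{kl}$ and $p'$ as internal functions of $(g,p)$.
Consequently the entries of $h_g$ form internal families indexed by $G_d(R)$.
So does $\alpha_g(x)$ for each fixed $x \in K$.
Moreover each $\alpha_g$ sends internal families to internal families.

We now apply Theorem~\ref{res: field} and identify $K$ with $\kk_s$.
By (\ref{eqn: distance}) this identifies $B$ with $\Cone(X,s)$.
Each $\alpha_g$ is the identity or, if $\kk = \C$, the complex conjugation.
The latter acts on $\Cone(X,s)$ like the element of $L$ which conjugates the coordinates in our basis of $\mathfrak g$.
The set of $g \in G_d(R)$ for which it occurs is internal, as one sees by looking at $\alpha_g(\sqrt{-1})$.
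Hence the action of $G_d$ is given by a homomorphism to $L(\R_s)$.
By Theorem~\ref{res: field}\,(1), its restriction to $G_d(R)$ lifts to an internal family of moderate matrices.
Replace each matrix by a nearest point of $L^*$.
By Lemma~\ref{res: Hormander} this change is negligible, and we get an internal lift $\rho_R : G_d(R) \to L^*$.

The maps $\rho_R$ agree up to negligible errors on their common domains.
By saturation there is an internal map $\rho : G^* \to L^*$ which is within $e^{-js}$ of $\rho_R$ on $G_d(R)$ for all $j,R \in \N$.
It is a $(d,s)$-approximate representation, and it induces the given action of $G_d$ on $B$.
This action is transitive, and the bounded sets of $B$ are bounded in $C$.
So $\rho$ is geometric.
\end{proof}

Together with Theorem~\ref{res: weak}, this completes the proof of Theorem~\ref{res: main}.

\section{Application and comments}
\label{sec: comments}

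\begin{coro}
Let $\Gamma$ be a uniform lattice in a connected simple Lie group with finite center and real rank at least two.
A finitely generated group $G$ is quasi-isometric to $\Gamma$ if and only if some asymptotic cone of $G$ is homeomorphic to some asymptotic cone of $\Gamma$.
In this case $G$ is finitely presented and has Kazhdan's property (T).
\end{coro}

\begin{proof}
The cones of $\Gamma$ are homeomorphic to those of the associated symmetric space $X$.
If one of them is homeomorphic to a cone of $G$, then by Theorem~\ref{res: main} the quotient of $G$ by a finite normal subgroup is a uniform lattice in $L$.
All the assertions follow.
\end{proof}

Theorem~\ref{res: main} also has a local-to-global consequence which does not mention cones.
The radii below may be arbitrarily sparse, and the maps need not be related to each other.

\begin{coro}
Let $G$ be a finitely generated group and $k \geq 1$.
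Let $(r_n)$ be a sequence tending to infinity and let $c_n = o(r_n)$.
Assume that for every $n$ there is a $(k,c_n)$-quasi-isometric embedding $f_n$ of the ball of radius $r_n$ of $G$ into $X$, such that the $c_n$-neighborhood of its image contains the ball of radius $r_n/k$ about $f_n(1)$.
Then $G$ acts properly and co-compactly by isometries on $X$.
\end{coro}

\begin{proof}
Choose $d_n$ tending to infinity such that $c_n = o(d_n)$ and $d_n = o(r_n)$.
The maps $f_n$ induce a bi-Lipschitz homeomorphism from $\Cone(G,d)$ onto a cone of $X$.
\end{proof}

\paragraph{Recognizing peripheral subgroups.}
The main theorem of \cite{CHK} reads as follows.
Let $G$ be a finitely generated group which is finitely presented relative to a subgroup $P$.
Assume that $G$ is sparsely asymptotically tree-graded with respect to $P$.
This means that in some cone of $G$ every simple closed curve lies in a limit of cosets of $P$, and limits of almost surely distinct cosets share at most one point.
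Then $G$ is hyperbolic relative to $P$.
The same cone can now be used to identify $P$.

\begin{coro}
In this situation, assume that the limit of $P$ is homeomorphic to an asymptotic cone of $X$.
Then $P$ acts properly and co-compactly by isometries on $X$.
\end{coro}

\begin{proof}
As a peripheral subgroup, $P$ is finitely generated and undistorted \cite{Osi}.
Its limit is therefore homeomorphic to a cone of $P$, and Theorem~\ref{res: main} applies.
\end{proof}

\paragraph{The rank assumption.}
Theorem~\ref{res: main} fails in rank one.
All non-elementary hyperbolic groups and all rank one symmetric spaces of non-compact type have the same asymptotic cone \cite{DyuPol}.
This tree is also a cone of some groups which are not finitely presented \cite{OOS}.
Taking direct products shows that the theorem fails as soon as $X$ has a factor of rank one.

\paragraph{Other buildings.}
Two natural cases are not covered by our proof.
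\begin{itemize}
\item Does Theorem~\ref{res: main} hold for a product of irreducible symmetric spaces of rank at least two?
Each factor has its own field, hence its own scale, and these scales would have to be compared.
\item Assume that one cone of a finitely generated group is homeomorphic to an arbitrary thick irreducible Euclidean building of rank at least two.
Does the group act properly and co-compactly on a symmetric space or on a locally finite Euclidean building?
\end{itemize}

\end{document}
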